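\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\def\eg{\widehat{g}}
\def\nog{\widetilde{g}}
\def\GX{\mathcal{G}_X}
\def\D{\mathcal{D}}
\def\M{\mathcal{M}}
\def\SS{\mathcal{S}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\pos{\operatorname{pos}}
\def\name{\operatorname{name}}

\begin{document}

\begin{frontmatter}

\title{The Euler genus of $k$-sums and the complexity of the genus problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The genus of a graph formed by pasting two graphs together at $k$ vertices is studied. Richter's formula for 2-sums, on which the classification of excluded minors of connectivity 2 rests, is shown to have an exact counterpart for every $k$. The Euler genus of a $k$-sum is a minimum of $2^{O(k^2\log k)}$ sums of minor-monotone parameters of the two parts, and $2^{\Omega(k^2)}$ terms are necessary. The Euler genus and the nonorientable genus of an $n$-vertex graph of treewidth $k$ are computed in time $2^{O(k^2)}n$, and the exponent $k^2$ is proved optimal under the Exponential Time Hypothesis. For arbitrary simple graphs on $n$ vertices, the orientable, the nonorientable and the Euler genus are computed in time $2^{O(n^2)}$. Under the same hypothesis, none of them can be computed in time $2^{n^{2-\varepsilon}}$ for any $\varepsilon>0$.
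\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $g(G)$, $\nog(G)$ and $\eg(G)$ denote the orientable genus, the nonorientable genus and the Euler genus of a graph $G$. We call $G$ \emph{critical} if deleting or contracting any edge lowers $\eg$. Mohar and \v{S}koda \cite{MS1,MS2} described the critical graphs of connectivity 2 and determined all excluded minors of connectivity 2 for the Klein bottle. Their starting point is a theorem of Richter \cite{Richter}. If two connected graphs $G_1,G_2$ meet in two vertices $x,y$, and $G_i^+=G_i+xy$, then
\begin{equation}\label{eq-richter}
\eg(G_1\cup G_2)=\min\{\eg(G_1)+\eg(G_2)+2,\ \eg(G_1^+)+\eg(G_2^+)\}.
\end{equation}
The building blocks in \cite{MS1,MS2}, among them cascades and hoppers, are defined by the effect of minor-operations on the two parameters in (\ref{eq-richter}).

Less is known about graphs meeting in $k\ge3$ vertices. Archdeacon \cite{Arch1} proved that the nonorientable genus is additive up to an error depending only on $k$; see also Miller \cite{Miller}. For the orientable genus there is a formula when $k=2$ \cite{DGH}, but even approximate additivity fails when $k=3$ \cite{Arch2}. We show that (\ref{eq-richter}) extends to every $k$, with $2^{O(k^2\log k)}$ terms and with minor-monotone parameters (Theorem~\ref{th-formula}). At least $2^{\Omega(k^2)}$ terms are needed (Theorem~\ref{th-terms}). It follows that the parts of critical graphs with a $k$-vertex-cut belong to finitely many classes of the kind introduced in \cite{MS1}, whatever the genus. We do not enumerate these classes.

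The behavior of the genus across small cuts also governs the cost of computing it. The problem is NP-hard \cite{Tho1}, and it is solvable in linear time for each fixed surface \cite{Mohar}. Answering a question of Robertson, Kawarabayashi, Mohar and Reed \cite{KMR} announced an algorithm with running time $f(k)n$ for $n$-vertex graphs of treewidth $k$, for some function $f$. The explicit bounds that we know involve a second parameter: the Euler genus $h$ in the bound $2^{O((k+h)\log(k+h))}n$ of Kociumaka and Pilipczuk \cite{KP}, or the maximum degree in the work of Gross \cite{Gross}. Without using \cite{KMR}, we compute $\eg$ and $\nog$ in time $2^{O(k^2)}n$ (Theorem~\ref{th-algorithm}). Under the Exponential Time Hypothesis (ETH), time $2^{o(k^2)}n^{O(1)}$ is impossible (Theorem~\ref{th-lower-tw}).

Finally, we consider arbitrary simple graphs on $n$ vertices. Trying all embeddings takes time $2^{O(n^2\log n)}$. We lower this to $2^{O(n^2)}$ and prove that little more can be gained. Under ETH, each of $g$, $\nog$ and $\eg$ requires time $2^{n^{2-o(1)}}$ (Theorem~\ref{th-lower-n}). We know of no earlier lower bound for the genus problem with an exponent superlinear in $n$. The closest precedent that we know is the bound of Kowalik and Soca{\l}a \cite{KS} for list edge-coloring.

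Several ingredients have a history. Re-embedding a graph to limit the interaction between two of its parts is the idea behind the additivity theorems cited above. The pruning in Section~\ref{sc-treewidth} follows the rank-based method of Bodlaender, Cygan, Kratsch and Nederlof \cite{BCKN}. The signs in Section~\ref{sc-diagrams} use the cancellation that expresses Hamilton cycles by determinants and permanents \cite{GJ}. The toroidal gadgets in Section~\ref{sc-triangles} are adapted from Holyer \cite{Hol2} and Colbourn \cite{Col}. Section~\ref{sc-foldings} uses harmonious colorings \cite{LM} and the sphere argument of Behrend \cite{Beh}, in the manner of Ruzsa and Szemer\'edi \cite{RSz}.

\section{Preliminaries}

For background on embeddings we refer to \cite{MT}. Graphs have no loops. They may have parallel edges in Sections~\ref{sc-mixed} and~\ref{sc-terminals}, while the inputs of algorithms are simple and connected. Running times refer to a random access machine with words of logarithmic length.

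An \emph{embedding} $\Pi=(\pi,\lambda)$ of $G$ consists of a cyclic permutation $\pi_v$ of the edges at each vertex $v$ and a signature $\lambda\colon E(G)\to\{1,-1\}$. For each edge $e$ at $v$ we introduce two \emph{flags}, $(e,v,-)$ and $(e,v,+)$. An edge $e=uv$ has two \emph{sides}, each pairing a flag of $e$ at $u$ with a flag of $e$ at $v$. The paired flags have opposite signs if $\lambda(e)=1$, and equal signs otherwise. An \emph{angle} at $v$ is a pair $((e,v,+),(\pi_v(e),v,-))$. The sides and the angles are two perfect matchings of the flags, and the cycles of their union are the \emph{faces}. An isolated vertex counts as one face. If $G$ has $c$ components and $\Pi$ has $f$ faces, then
$$\eg(\Pi)=2c-|V(G)|+|E(G)|-f.$$
The embedding is \emph{orientable} if its negative edges form an edge-cut, possibly empty.

We shall alter embeddings by keeping the sides and changing the angles. A perfect matching of the flags at $v$ can serve as the set of angles at $v$ precisely when it forms a single cycle with the pairs of flags that belong to a common edge. This is the \emph{vertex cycle} of $v$. Directing all vertex cycles recovers $\pi$ and $\lambda$.

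Two angles $(a,b)$ and $(c,d)$ at the same vertex can be re-paired in two ways. The \emph{reversal} replaces them by $\{a,c\},\{b,d\}$, and the \emph{exchange} replaces them by $\{a,d\},\{c,b\}$. The following facts are seen by tracing the cycles involved.

\begin{observation}\label{obs-repair}
\begin{enumerate}[label=\rm(\roman*)]
\item A reversal yields an embedding. Its signature is obtained by changing the signs of the edges in one of the two intervals of the rotation between the two angles. Either interval may be used.
\item Re-pairing two pairs of a perfect matching lowers the number of cycles in its union with another perfect matching by at most one.
\item Suppose that one face passes through both angles. If it passes them in the same direction, the exchange splits it in two. Otherwise the reversal does.
\end{enumerate}
\end{observation}

The Euler genus is additive over blocks \cite{SB}. If $G$ is connected and has a cycle, then $\nog(G)=\eg(G)$ when some embedding of minimum Euler genus is nonorientable. Otherwise $\nog(G)=\eg(G)+1$, and this value is attained by changing the sign of an edge on a cycle in a minimum embedding.

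\section{Mixed angles}\label{sc-mixed}

For $A\subseteq E(G)$, let $\partial A$ be the set of vertices incident both with an edge in $A$ and with an edge outside $A$. An angle is \emph{$A$-mixed} if exactly one of its two flags belongs to an edge of $A$. If there are $2s>0$ such angles at $v$, then $A$ forms $s$ intervals in the rotation at $v$. We show that $s$ can be bounded at no cost in genus.

\begin{lemma}\label{lm-mixed}
Let $\Pi$ be an embedding of $G$ of minimum Euler genus, and let $|\partial A|\le k$. Then $G$ has an embedding $\Pi'$ of minimum Euler genus such that:
\begin{enumerate}[label=\rm(\roman*)]
\item every angle of $\Pi$ that is not $A$-mixed is an angle of $\Pi'$;
\item if $\Pi$ is nonorientable, then so is $\Pi'$;
\item every vertex has at most $8k$ angles that are $A$-mixed in $\Pi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the embeddings of minimum Euler genus satisfying (i) and (ii), choose $\Pi'$ with the fewest mixed angles. All changes below involve only mixed angles, so they preserve (i). A mixed angle $(a,b)$ is of the \emph{first kind} if $a$ belongs to an edge of $A$, and of the \emph{second kind} otherwise. The two kinds alternate around a vertex. Suppose that some vertex $v$ has more than $8k$ mixed angles.

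We claim that no face contains two mixed angles at $v$. Suppose that $\alpha$ and $\beta$ are two such angles. The face passes them in the same direction, since otherwise a reversal would lower the Euler genus. Choose a third mixed angle at $v$ so that the three are not all of one kind, and list them as $(a_1,b_1),(a_2,b_2),(a_3,b_3)$ in their cyclic order. Replace them by
$$(a_1,b_2),\quad(a_2,b_3),\quad(a_3,b_1).$$
This interchanges two intervals of the rotation, so it gives an embedding with the same signature. It can be carried out as the exchange of $\alpha$ and $\beta$ followed by one more re-pairing. By Observation~\ref{obs-repair}, the number of faces does not drop. The angle $(a_i,b_{i+1})$ is mixed only if the old angles with indices $i$ and $i+1$ were of the same kind, so just one new angle is mixed. This contradicts the choice of $\Pi'$ and proves the claim.

There are more than $4k$ angles $\alpha_i=(a_i,b_i)$ of the first kind at $v$, and they lie on distinct faces $F_i$. Every face has an even number of mixed angles. By the claim, $F_i$ therefore has a mixed angle $\beta_i$ at a vertex $w_i\in\partial A\setminus\{v\}$. Traverse $F_i$ so that it passes from $a_i$ to $b_i$, and record whether it passes $\beta_i$ in the direction of the vertex cycle of $w_i$. There are fewer than $2k$ possibilities for $w_i$ together with this record. Hence three indices, say $1,2,3$, have the same vertex $w$ and the same record.

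For $1\le i<j\le3$, let $\Pi_{ij}$ be obtained by the reversal of $\alpha_i,\alpha_j$ and the reversal of $\beta_i,\beta_j$. Removing $\alpha_i$ and $\beta_i$ cuts $F_i$ into a path $P_i$ starting at $b_i$ and a path $Q_i$ ending at $a_i$. Since the records agree, $P_i\cup P_j$ and $Q_i\cup Q_j$ close up into two faces of $\Pi_{ij}$. Thus $\Pi_{ij}$ has minimum Euler genus. Its two new angles at $v$ are not mixed, and the number of mixed angles at $w$ has not grown.

It remains to see that some $\Pi_{ij}$ satisfies (ii). The angles $\alpha_1,\alpha_2,\alpha_3$ divide the edges at $v$ into three intervals, one for each pair $ij$, and the same is true at $w$. Let $D_{ij}$ be the symmetric difference of the two intervals belonging to $ij$. If $L$ is the set of negative edges of $\Pi'$, then $L\triangle D_{ij}$ is that of $\Pi_{ij}$. The set $D_{12}\triangle D_{13}\triangle D_{23}$ is the edge-cut defined by $\{v,w\}$. If all three sets $L\triangle D_{ij}$ are edge-cuts, then so is their symmetric difference, and hence so is $L$. Therefore some $\Pi_{ij}$ is nonorientable whenever $\Pi'$ is. This again contradicts the choice of $\Pi'$.
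\end{proof}

Property (i) allows us to treat many cuts at once. A family of sets is \emph{laminar} if any two of its members are disjoint or nested.

\begin{theorem}\label{th-thin}
Let $\mathcal A$ be a laminar family of subsets of $E(G)$ with $|\partial A|\le k$ for all $A\in\mathcal A$. Then $G$ has an embedding of minimum Euler genus in which each $A\in\mathcal A$ forms at most $4k$ intervals at each vertex. It can be chosen nonorientable if some embedding of minimum Euler genus is nonorientable.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lm-mixed} to the members of $\mathcal A$ in order of increasing size. When $A$ is treated, every earlier set $B$ is contained in $A$ or disjoint from it. An angle with both flags on edges of $B$ is then not $A$-mixed, so it survives. Consequently the number of $B$-mixed angles at a vertex does not increase.
\end{proof}

\section{Graphs with terminals}\label{sc-terminals}

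Fix a set $X$ of $k\ge2$ vertices, the \emph{terminals}, and let $\GX$ be the class of graphs whose vertex set contains $X$. The \emph{$k$-sum} $G_1\oplus G_2$ is obtained from disjoint copies of $G_1,G_2\in\GX$ by identifying equal terminals. Minors in $\GX$ are formed without deleting terminals or identifying two of them. Since adding an edge raises the Euler genus by at most 2, so does identifying two vertices. Hence
\begin{equation}\label{eq-trivial}
\max\{\eg(G_1),\eg(G_2)\}\le\eg(G_1\oplus G_2)\le\eg(G_1)+\eg(G_2)+2k.
\end{equation}

A \emph{partial embedding} $\Theta$ of $G\in\GX$ consists of a signature, a rotation at each non-terminal, and a partition of the edges at each terminal into nonempty sequences, called \emph{sectors}. Consecutive edges of a sector form an angle as before. A sector $s=(e_1,\dots,e_r)$ at $x$ leaves two flags outside all angles, namely its \emph{ends} $s^-=(e_1,x,-)$ and $s^+=(e_r,x,+)$. The sides and angles now form cycles and paths. We write $f(\Theta)$ for the number of cycles plus the number of isolated non-terminals. The paths define a perfect matching of the ends.

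A \emph{state} is a finite set of abstract sectors, each assigned to a vertex and having ends $s^-$ and $s^+$, together with a perfect matching of all the ends. The pairs of this matching are the \emph{strands}. States are considered up to renaming the sectors. Every partial embedding has a state.

\begin{theorem}\label{th-formula}
There are $N=2^{O(k^2\log k)}$ pairs of minor-monotone parameters $P_i,Q_i\colon\GX\to\ZZ$ such that, for all $G_1,G_2\in\GX$,
\begin{equation}\label{eq-formula}
\eg(G_1\oplus G_2)=\min_{1\le i\le N}\bigl(P_i(G_1)+Q_i(G_2)\bigr).
\end{equation}
Each of these parameters differs from $\eg$ by at most a constant depending on $k$.
\end{theorem}

\begin{proof}
For a state $\sigma$, let $f_\sigma(G)$ be the maximum of $f(\Theta)$ over the partial embeddings of $G$ with state $\sigma$, or $-\infty$ if there is none. Given two states $\sigma,\tau$, order the sectors of both cyclically at each terminal, and pair the positive end of each sector with the negative end of the next. Let $F(\sigma,\tau)$ be the largest number of cycles that these pairs can form with the strands, plus the number of terminals without a sector.

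Partial embeddings of $G_1$ and $G_2$, together with such cyclic orders, give an embedding of $G_1\oplus G_2$. Conversely, an embedding of $G_1\oplus G_2$ splits into two partial embeddings whose sectors are the intervals of $E(G_1)$ and $E(G_2)$. At a terminal that meets only one part, we cut the rotation at any angle. By Lemma~\ref{lm-mixed}, the maximum number of faces of $G_1\oplus G_2$ is therefore the maximum of
$$f_\sigma(G_1)+f_\tau(G_2)+F(\sigma,\tau)$$
over the states with at most $4k$ sectors at each terminal. There are $2^{O(k^2\log k)}$ such states.

Let $a(G)=2c_0(G)-|V(G)\setminus X|+|E(G)|$, where $c_0(G)$ counts the components without terminals. An index $i$ consists of two states $\sigma,\tau$ as above and two partitions $p,q$ of $X$. Put
$$P_i'(G_1)=a(G_1)-f_\sigma(G_1),\qquad Q_i'(G_2)=a(G_2)-f_\tau(G_2)+2|p\vee q|-k-F(\sigma,\tau),$$
where $p\vee q$ is the finest common coarsening. We use these values when the components of $G_1$, respectively $G_2$, induce the partition $p$, respectively $q$, on $X$, and we use $\infty$ otherwise. By Euler's formula, (\ref{eq-formula}) holds for $P_i'$ and $Q_i'$. Discard the indices for which one of these functions is identically $\infty$.

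To obtain minor-monotone parameters, define
$$P_i(G_1)=\sup_{H\in\GX}\bigl(\eg(G_1\oplus H)-Q_i'(H)\bigr),\qquad Q_i(G_2)=\sup_{H\in\GX}\bigl(\eg(H\oplus G_2)-P_i(H)\bigr).$$
In the following estimates the constants depend on $k$. Fixing a graph on which $P_i'$ is finite and using (\ref{eq-trivial}), we get $Q_i'\ge\eg-O(1)$. By (\ref{eq-trivial}) again, $P_i\le\eg+O(1)$. Fixing one $H$ with $Q_i'(H)<\infty$ gives $P_i\ge\eg-O(1)$. The last two steps, applied to the definition of $Q_i$, give $|Q_i-\eg|=O(1)$.

Both parameters are suprema of minor-monotone functions, so they are minor-monotone. Their definitions give $P_i\le P_i'$, $Q_i\le Q_i'$ and $P_i(G_1)+Q_i(G_2)\ge\eg(G_1\oplus G_2)$. This proves (\ref{eq-formula}).
\end{proof}

Following \cite{MS1}, let $\M(G_1)$ be the set of edge deletions and contractions available in $G_1\in\GX$. Let $\Delta_j(P)$ be the set of those that lower the parameter $P$ by at least $j$.

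\begin{corollary}\label{cr-classes}
For every $k$ there is a finite set of vectors $\delta$ of nonnegative integers with the following property. For every $k$-sum $G=G_1\oplus G_2$ there is a vector $\delta$ in this set such that an operation in $\M(G_1)$ lowers $\eg(G)$ if and only if it belongs to $\bigcup_i\Delta_{\delta_i+1}(P_i)$. In particular, if $G$ is critical, then
$$\M(G_1)=\bigcup_{i=1}^N\Delta_{\delta_i+1}(P_i).$$
\end{corollary}

\begin{proof}
Take $\delta_i=P_i(G_1)+Q_i(G_2)-\eg(G)$ and apply (\ref{eq-formula}). The last assertion of Theorem~\ref{th-formula} bounds $\delta_i$ in terms of $k$.
\end{proof}

For the two parameters in (\ref{eq-richter}) and $\delta=(0,0)$, the displayed equation is condition (C1) in the definition of cascades \cite{MS2}. The estimates in the proof of Theorem~\ref{th-formula} also show that a finite formula of this form forces approximate additivity. By \cite{Arch2}, the orientable genus has no such formula when $k\ge3$.

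The number of terms in (\ref{eq-formula}) is optimal up to the logarithm in the exponent.

\begin{theorem}\label{th-terms}
Let $k\ge3$. If (\ref{eq-formula}) holds for some real-valued functions $P_i,Q_i$, then $N\ge2^{\binom{k-2}{2}}$.
\end{theorem}

\begin{proof}
Fix $r\in X$. For a connected simple graph $K$ with vertex set $X\setminus\{r\}$, let $G_K$ be obtained from the edgeless graph on $X$ by adding, for each edge $xy$ of $K$, a vertex adjacent to $r,x,y$. The graph $G_K\oplus G_{K'}$ is simple, connected and bipartite. It has $k+t$ vertices and $3t$ edges, where $t=|E(K)|+|E(K')|$. Thus
\begin{equation}\label{eq-quad}
\eg(G_K\oplus G_{K'})\ge2-k+t/2,
\end{equation}
with equality if and only if there is an embedding whose faces all have length 4. If $xy$ belongs to just one of $K,K'$, then $x$ and $y$ have only one common neighbor. The angle between $x$ and $y$ at that neighbor lies on no face of length 4, so the inequality is strict.

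Suppose that $K=K'$. For each non-terminal, take a triangle whose corners are labeled by its three neighbors. Glue the sides of these triangles in pairs, respecting the labels, and call each glued pair a \emph{seam}. Choose the gluing so that the resulting closed surface has as few vertices as possible. Suppose that two seams labeled $\{x,y\}$ end at different vertices labeled $x$. Both other ways of pairing their four sides merge these two vertices. At least one of the two ways does not split a vertex labeled $y$, as in Observation~\ref{obs-repair}(i). This contradicts minimality.

Hence all seams with the same label have the same ends. Every vertex labeled $x\ne r$ meets a seam labeled $\{r,x\}$, so there is only one such vertex. Since $K$ is connected, there is also only one vertex labeled $r$. Joining the center of each triangle to its corners and erasing the seams gives equality in (\ref{eq-quad}).

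Now suppose that one index attains the minimum in (\ref{eq-formula}) for both $G_K\oplus G_K$ and $G_{K'}\oplus G_{K'}$, where $K\ne K'$. Then
$$\eg(G_K\oplus G_{K'})+\eg(G_{K'}\oplus G_K)\le\eg(G_K\oplus G_K)+\eg(G_{K'}\oplus G_{K'}),$$
contrary to what we have just proved. There are $2^{\binom{k-2}{2}}$ graphs $K$ containing a fixed spanning star, and the theorem follows.
\end{proof}

\section{States and diagrams}\label{sc-diagrams}

In this section we map states into a space of dimension $2^{O(k^2)}$, in a way that is compatible with the operations from which embeddings are built.

Let $R=\QQ[z]$, and let $\SS$ be the free $R$-module generated by the states. To \emph{join} two ends $a,b$ means to delete them and to update the strands as follows. If $\{a,b\}$ is a strand, it is deleted and the result is multiplied by $z$. Otherwise the strands $\{a,a'\}$ and $\{b,b'\}$ are replaced by $\{a',b'\}$. Thus $z$ records a completed face. We use four operations, extended linearly to $\SS$.
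\begin{enumerate}[label=\rm(\alph*)]
\item The product $\sigma\tau$ is the disjoint union of the states $\sigma$ and $\tau$.
\item $M_x\sigma$ is a sum over all ordered pairs $(s,t)$ of distinct sectors at $x$. In the term for $(s,t)$, we join $s^+$ to $t^-$ and make $s^-,t^+$ the ends of a new sector.
\item $C_x\sigma$ is obtained by joining $s^+$ to $s^-$ if $s$ is the only sector at $x$. If $x$ does not have exactly one sector, then $C_x\sigma=0$.
\item $B_{x,q}\sigma=\sigma$ if $\sigma$ has at most $q$ sectors at $x$, and $B_{x,q}\sigma=0$ otherwise.
\end{enumerate}

A \emph{port} is a triple $(x,c,\pm)$, where $x$ is a vertex and $c\in\{0,1\}$ is a \emph{color}. A \emph{diagram} consists of a finite set of ends, each assigned to a port, a perfect matching of the ends into strands, and a linear order on the ends at each port. Let $\D$ be the $R$-module generated by the isomorphism classes of diagrams, subject to the following relations: interchanging two ends in the order at a port of color $c$ multiplies the diagram by $(-1)^c$. The product of two diagrams is their disjoint union, with the ends of the first factor placed first at each port. It is well defined on $\D$. The empty diagram occurs in no relation, so it spans a copy of $R$.

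Let $\sigma$ be a state and let $\kappa$ color its sectors with 0 and 1. Order the sectors arbitrarily. For a sector $s$ at $x$, assign $s^\pm$ to the port $(x,\kappa(s),\pm)$, and order each port accordingly. A different order of the sectors permutes the ports $(x,c,+)$ and $(x,c,-)$ in the same way. Therefore the resulting element $[\sigma,\kappa]$ of $\D$ does not depend on the order. Define an $R$-linear map $\Psi\colon\SS\to\D$ by
$$\Psi(\sigma)=\sum_\kappa[\sigma,\kappa].$$

\begin{lemma}\label{lm-intertwine}
We have $\Psi(\sigma\tau)=\Psi(\sigma)\Psi(\tau)$. If $O$ is one of $M_x$, $C_x$, $B_{x,q}$, then there is an $R$-linear map $\overline O\colon\D\to\D$ with $\Psi O=\overline O\Psi$.
\end{lemma}

\begin{proof}
The first assertion follows by ordering the sectors of $\sigma$ before those of $\tau$. The relations preserve the number of ends at each port, and the number of sectors at $x$ equals the number of ends at its two positive ports. This gives the assertion for $B_{x,q}$.

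For a diagram $d$, let $d_{ij}$ be the result of joining the $i$th end at $(x,c,+)$ to the $j$th end at $(x,c,-)$. Put
$$J_{x,c}(d)=\sum_{i,j}(-1)^{c(i+j)}d_{ij}.$$
Consider the term belonging to a fixed pair of ends, and interchange two consecutive ends at some port. If neither of them is being joined, the same interchange takes place in $d_{ij}$. Otherwise $i$ or $j$ changes by one and $d_{ij}$ is unchanged. In both cases the term is multiplied by the sign that the relations prescribe for $d$. So $J_{x,c}$ is well defined on $\D$, term by term.

The terms of $J_{x,c}[\sigma,\kappa]$ correspond to ordered pairs $(s,t)$ of sectors at $x$ of color $c$. Suppose first that $s\ne t$, and order the sectors so that $s$ is first and $t$ is second. Then $i=1$ and $j=2$. After the joining, $s^-$ and $t^+$ are first at their ports. Hence the term is $(-1)^c$ times the diagram of the $(s,t)$-term of $M_x\sigma$, with the new sector colored $c$.

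If $s=t$, order $s$ first. Then $i=j=1$, and the term is the diagram of the state obtained by joining $s^+$ to $s^-$. This does not depend on the color of $s$.

Now apply $J_{x,0}-J_{x,1}$ and sum over $\kappa$. The terms with $s=t$ cancel in pairs, and the others add up to $\Psi(M_x\sigma)$. So we may take $\overline{M_x}=J_{x,0}-J_{x,1}$. For $\overline{C_x}$, we project onto the diagrams with exactly one end at the positive ports of $x$ and then apply $J_{x,0}$.
\end{proof}

\begin{lemma}\label{lm-dimension}
Consider the states with at most $s$ sectors on a fixed set of $k$ vertices. There is a set of $2^{O(s+k^2)}$ diagrams such that, for each of these states $\sigma$, an expression of $\Psi(\sigma)$ as an integer combination of these diagrams can be found in time $2^{O(s+k^2)}$.
\end{lemma}

\begin{proof}
The \emph{shape} of a diagram records the number of strands between each unordered pair of ports, equal or not. There are $p=\binom{4k+1}{2}$ such pairs and at most $s$ strands. So there are at most $\binom{s+p}{p}\le2^{s+p}$ shapes. Fix one diagram of each shape. Any diagram can be turned into the fixed one of its shape by reordering its ports, and the resulting sign is computed in polynomial time. We do this for each of the at most $2^s$ colorings of $\sigma$.
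\end{proof}

\section{Graphs of bounded treewidth}\label{sc-treewidth}

A \emph{decomposition} of $G$ is a rooted binary tree whose leaves are the edges of $G$. For a node $t$, let $A_t$ be the set of leaves below $t$. These sets form a laminar family. Suppose that $|\partial A_t|\le k$ for all $t$, where $k\ge1$. An embedding is \emph{thin} if each $A_t$ forms at most $4k$ intervals at each vertex.

\begin{lemma}\label{lm-dp}
Let a connected graph $G$ and such a decomposition be given, and fix one of the classes ``orientable'' and ``nonorientable''. If the class contains a thin embedding of $G$, then in time $2^{O(k^2)}|E(G)|$ we can find an embedding in the class that has at least as many faces as every thin embedding in the class.
\end{lemma}

\begin{proof}
We first describe a process that generates all thin embeddings. It treats the nodes from the leaves upwards. At a node $t$ it produces a list, with repetitions allowed, of partial embeddings of the graph formed by $A_t$, with terminals $\partial A_t$.
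\begin{enumerate}[label=\rm(\arabic*)]
\item If $t$ is a leaf $uv$, let $Y=\{u,v\}$ and start with the two partial embeddings of this edge with terminals $Y$. If $t$ has children $t_1,t_2$, let $Y=\partial A_{t_1}\cup\partial A_{t_2}$ and start with all unions of a member of the list of $t_1$ and a member of the list of $t_2$.
\item For each $x\in Y$, repeat the following $8k$ times: add to the list all partial embeddings obtained from its members by concatenating two sectors at $x$.
\item For each $x\in\partial A_t$, delete the members with more than $4k$ sectors at $x$. For each $x\in Y\setminus\partial A_t$, delete the members with more than one sector at $x$, and in the others close the sector into a rotation at $x$.
\end{enumerate}
The list at the root consists of embeddings of $G$. It contains every thin embedding, because the intervals of $A_t$ at a vertex are concatenations of the at most $8k$ intervals of $A_{t_1}$ and $A_{t_2}$. Represent a member $\Theta$ with state $\sigma$ by $z^{f(\Theta)}\sigma\in\SS$. Then the steps of the process act as the product and as the operators $1+M_x$, $B_{x,4k}$ and $C_x$.

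To keep track of orientability, consider the functions $h\colon V(G)\to\{1,-1\}$ with $\lambda(uv)=h(u)h(v)$ for all $uv\in A_t$. The \emph{label} of a member at $t$ is the set of their restrictions to $\partial A_t$. It is empty or a coset in $\{1,-1\}^{\partial A_t}$, so there are $2^{O(k^2)}$ labels. The label of a union is determined by the labels of its two parts, and steps (2) and (3) do not change it. At the root, the label is nonempty exactly for the orientable embeddings.

The algorithm runs this process, but it \emph{prunes} the current list after every single operation. For each label, it scans the members with that label in order of nonincreasing $f(\Theta)$. A member is kept only if the coefficient vector given by Lemma~\ref{lm-dimension} for its state is outside the rational span of the vectors of the members already kept.

We claim that a pruning does not lower the largest number of faces of an embedding in the fixed class that the rest of the process can produce. Take a member $\Theta$ with state $\sigma$ and label $\omega$. Imagine finishing the process with no further pruning, with $\Theta$ as the only member of the current list and with the other lists as they stand. Let $\Phi(\Theta)$ be the sum of $z^{f}$ over the embeddings in the class so produced, where $f$ is the number of faces. Which choices from the other lists lead to the fixed class depends only on $\omega$. By Lemma~\ref{lm-intertwine}, it follows that
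$$\Phi(\Theta)=z^{f(\Theta)}\Lambda_\omega(\Psi(\sigma)),$$
where $\Lambda_\omega$ is a linear map that depends on $\Theta$ only through $\omega$.

If $\Theta$ is discarded, then $\Psi(\sigma)=\sum_ic_i\Psi(\sigma_i)$ with $c_i\in\QQ$. Here the $\sigma_i$ are the states of kept members $\Theta_i$ with label $\omega$ and $f(\Theta_i)\ge f(\Theta)$. Hence $\deg\Phi(\Theta)\le\max_i\deg\Phi(\Theta_i)$, where $\deg0=-\infty$. The degree of $\Phi$ is the largest number of faces obtainable, so the claim follows. Therefore the best embedding of the fixed class in the final list is as required.

Every state that occurs has at most $8k$ sectors at each of at most $2k$ vertices. By Lemma~\ref{lm-dimension}, a pruned list has $2^{O(k^2)}$ members. One operation, followed by Gaussian elimination, thus takes time $2^{O(k^2)}$. There are $O(k^2)$ operations at each of the $O(|E(G)|)$ nodes. For each member we store only its state, its label, the number $f(\Theta)$, and a record of the operation that created it. The final embedding is rebuilt from these records.
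\end{proof}

\begin{theorem}\label{th-algorithm}
Let $G$ be a simple connected graph on $n$ vertices.
\begin{enumerate}[label=\rm(\alph*)]
\item If $G$ has treewidth $k$, then $\eg(G)$ and $\nog(G)$, with embeddings attaining them, can be computed in time $2^{O(k^2)}n$.
\item Each of $g(G)$, $\nog(G)$ and $\eg(G)$ can be computed in time $2^{O(n^2)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $G$ is not a tree. For (a), a tree-decomposition of width at most $2k+1$ can be found in time $2^{O(k)}n$ \cite{Kor}. The standard conversion to a branch-decomposition \cite{RS} gives a decomposition with $|\partial A_t|\le2k+2$. Also $|E(G)|\le kn$. Apply Lemma~\ref{lm-dp} to both classes. By Theorem~\ref{th-thin}, we obtain an embedding of minimum Euler genus, and a nonorientable one if there is any. This determines $\eg(G)$ and $\nog(G)$.

For (b), apply Lemma~\ref{lm-dp} with any decomposition and with $k=n$. Every embedding is then thin.
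\end{proof}

\section{Triangle decompositions}\label{sc-triangles}

We turn to lower bounds. In this section, the genus is related to partitions of the edge set into triangles, called \emph{triangle decompositions}.

Let $T$ be a connected simple graph with $m\ge1$ edges whose vertices have \emph{types} in $\ZZ_3$, with adjacent vertices of different types. Direct each edge from type $i$ to type $i+1$. For each edge $u\to v$, add a new vertex $p$ of the third type, called an \emph{ear}, and two \emph{outer arcs} $u\to p$ and $p\to v$. Let $T^+$ be the resulting graph. Its triangles are those of $T$ and the $m$ ear triangles. Every outer arc leads from some type $i$ to type $i-1$.

A \emph{folding} of $T^+$ is a graph $H$ obtained by identifying vertices of equal type so that:
\begin{enumerate}[label=\rm(F\arabic*)]
\item no two edges become parallel;
\item every triangle of $H$ is the image of a triangle of $T^+$.
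\end{enumerate}
We identify the edges and triangles of $H$ with those of $T^+$. Let $G(H)$ consist of $H$, a disjoint copy $H'$ of $H$, and a \emph{cross edge} $xy'$ for each outer arc $x\to y$ of $H$. Here $y'$ is the copy of $y$. The graph $G(H)$ is simple and connected, and it has $8m$ edges.

\begin{lemma}\label{lm-double}
Let $G=G(H)$ and $b=2-|V(G)|+10m/3$. If $T$ has a triangle decomposition, then $2g(G)=\eg(G)=b$. Otherwise $2g(G)\ge\eg(G)>b$.
\end{lemma}

\begin{proof}
A triangle containing a cross edge would contain two cross edges with a common end. Their other ends have the same type and lie in the same copy of $H$, so they are not adjacent. Hence every triangle of $G$ lies in $H$ or in $H'$.

Consider an embedding of $G$ with $f$ faces. No triangle bounds two faces, since $G$ is connected and is not a triangle. Suppose that in $H$ exactly $t_0$ triangles of $T$ and $t_1$ ear triangles bound faces. Then $t_1\le m$, and counting the sides of the edges of $T$ gives $3t_0+t_1\le2m$. So $t_0+t_1\le4m/3$. If equality holds, then $t_1=m$ and the $t_0$ triangles decompose $T$. The same applies to $H'$. All other faces have length at least 4, so $16m\ge4f-8m/3$, that is, $f\le14m/3$. Thus $\eg(G)\ge b$, and equality requires a triangle decomposition of $T$.

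Conversely, let a triangle decomposition be given. As faces we take its triangles and all ear triangles, both in $H$ and in $H'$. At a vertex $y$ of $H$, the corners of these triangles link each outer arc leaving $y$ to an outer arc entering $y$. The link is direct if the arcs come from an ear, and otherwise it runs through three triangles. This defines a bijection $\tau_y$ from the leaving to the entering outer arcs. Choose a bijection $\rho_y$ from the entering to the leaving outer arcs such that $\tau_y\rho_y$ is a single cycle. For each outer arc $x\to y$, with $\rho_y(x\to y)=(y\to w)$, add the face $y\,x\,y'\,w'$.

Direct the triangles of the decomposition in $H$ along their edges, and the ear triangles in $H$ along their outer arcs. Direct all triangles in $H'$ the opposite way, and the quadrangles in the order written. Then every edge of $G$ is traversed exactly once in each direction.

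Around $y$, an entering outer arc $a$ is followed by the cross edge of $\rho_y(a)$, then by $\rho_y(a)$, and then, through the triangles, by $\tau_y\rho_y(a)$. Around $y'$, the copy of $a$ is followed by the cross edge of $a$, then by the copy of $\rho_y(a)$, and then by the copy of $\tau_y\rho_y(a)$. So the corners at each vertex form a single cycle. We have constructed an orientable embedding with $8m/3+2m=14m/3$ faces, and its Euler genus is $b$.
\end{proof}

A \emph{system} is a connected bipartite graph $I$ whose nodes have degree 2 or 3 and whose two classes are called \emph{elements} and \emph{sets}. It is \emph{solvable} if some of the sets can be chosen so that each element has exactly one chosen neighbor. Subdividing an edge by four new nodes does not affect solvability, because it forces the new set next to the old element to be chosen exactly when the old set is.

\begin{lemma}\label{lm-gadget}
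From a system $I$ one can construct, in polynomial time, a typed graph $T=T(I)$ that has a triangle decomposition if and only if $I$ is solvable. The graph $T^+$ has bounded maximum degree. Its vertices can be assigned \emph{homes} in $V(I)$ so that each node is the home of a bounded number of vertices, and adjacent vertices have equal or adjacent homes.
\end{lemma}

\begin{proof}
Consider the triangulation of the torus with vertex set $\ZZ_{18}^2$ and edges from each $p$ to $p+(1,0)$, $p+(0,1)$ and $p-(1,1)$. The type of $(i,j)$ is $i+j$ modulo 3. Its triangles are the \emph{upper} ones $\{p,p+(0,1),p+(1,1)\}$ and the \emph{lower} ones $\{p,p+(1,0),p+(1,1)\}$. Each edge lies in one triangle of each sort. Deleting the three edges of the upper triangle at $p=(0,0)$ destroys this triangle and three lower ones. It leaves a hole bounded by the induced cycle
$$(0,0),\ (1,0),\ (1,1),\ (1,2),\ (0,1),\ (-1,0),$$
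which we call a \emph{rim}.

For each set $S$ of $I$, take a copy of the torus and make one hole for each neighbor of $S$, using translates by $(0,0)$, $(6,0)$ and $(12,0)$. This is the \emph{gadget} of $S$. For each element, identify the rims that represent it, vertex by vertex in the displayed order. The identifications respect types, and the result is $T$. Rims are induced 6-cycles, and no edge joins two different rims. Hence every triangle of $T$ lies in a single gadget.

Within a gadget, each rim edge lies in one triangle, which is upper. Every other edge lies in one upper and one lower triangle. The triangles of the gadget are connected through these other edges. So a triangle decomposition uses either all upper and no lower triangles of the gadget, or the reverse. In the first case the gadget covers all of its edges, and in the second it covers precisely its edges outside the rims. Thus triangle decompositions correspond to solutions of $I$, the chosen sets being those that use their upper triangles.

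The home of a rim vertex is its element, and the home of any other vertex of $T$ is the set of its gadget. The home of an ear is a set whose gadget contains the corresponding edge.
\end{proof}

\section{Foldings}\label{sc-foldings}

It remains to fold $T^+$ economically. We do this in two ways, first to obtain small pathwidth and then to obtain few vertices.

\begin{lemma}\label{lm-fold-tw}
Let $I$ be a system with $N$ nodes and let $T=T(I)$. In polynomial time one can find a folding $H$ of $T^+$ such that $G(H)$ has $O(N)$ vertices and pathwidth $O(\sqrt N)$.
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices of $T$ of types 0 and 1. Let $J$ be the graph on $U$ in which two vertices are adjacent if their distance in $T^+$ is at most 3. Its maximum degree $\Delta$ is bounded.

Put $t=\lceil\sqrt{|U|}\,\rceil$. We color $J$ greedily with $(\Delta^2+1)(t+1)$ colors, maintaining three conditions. No color is used more than $t$ times, vertices at distance at most 2 in $J$ have different colors, and no two edges of $J$ have the same pair of colors. For the next vertex these conditions exclude at most $t$, $\Delta^2$ and $t\Delta^2$ colors, respectively, so a color is available. Obtain $H$ by identifying the vertices of $U$ that have the same type and color.

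Condition (F1) holds for edges within $U$ because their pairs of colors differ. It holds for the other edges because the neighbors in $U$ of any vertex have different colors. A triangle of $H$ has a vertex $z$ of type 2, which was not identified with anything. Its other two vertices are images of neighbors $u,v$ of $z$, and they are joined by the image of an edge $u^*v^*$ of $T^+$. If $u,v\in U$, then $uv$ and $u^*v^*$ are edges of $J$ with the same colors, so they coincide. If $u\notin U$, then $u^*=u$. Then $v$ and $v^*$ have the same image and are at distance at most 3, so $v=v^*$. The case $v\notin U$ is symmetric. This proves (F2).

Delete from $G(H)$ the $O(\sqrt N)$ images of vertices of $U$ and their copies. Each remaining component is contained in the two copies of either a single ear or a type 2 vertex of $T$ together with its adjacent ears. These components have bounded size, which gives the bound on the pathwidth.
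\end{proof}

For the second folding we need the routing theorem of Bene\v{s} \cite{Ben} in the following form (see \cite[Section~3.2]{Lei}).

\begin{theorem}[Bene\v{s}]\label{th-benes}
For every permutation $\beta$ of $\{0,1\}^s$, one can find in time $2^{O(s)}$ permutations $\beta_0,\dots,\beta_{2s}$ such that $\beta_0$ is the identity, $\beta_{2s}=\beta$, and $\beta_i(w)$ and $\beta_{i+1}(w)$ differ in at most one bit for all $i$ and $w$.
\end{theorem}

\begin{lemma}\label{lm-fold-n}
Let $I$ be a $3$-regular system with $N$ nodes. In polynomial time one can find a system $I^*$, solvable if and only if $I$ is, and a folding of $T(I^*)^+$ with at most $\sqrt N\,2^{O(\sqrt{\log N})}$ vertices.
\end{lemma}

\begin{proof}
Let $d$ be the least integer with $2^{2d^2}\ge N$, and put $s=2d^2$. A \emph{position} is a pair $(x,y)$ of vectors in $\{0,\dots,2^d-1\}^d$. Written in binary, it is a string of $s$ bits. Give the nodes of $I$ distinct positions, and split $E(I)$ into three perfect matchings.

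Extend each matching to a permutation $\beta$ of the positions, taking each element to its matched set, and apply Theorem~\ref{th-benes}. Subdivide the matching edge that starts at position $w$ by $2s$ nodes with positions $\beta_1(w),\dots,\beta_{2s}(w)$. Since $4$ divides $2s$, the resulting system $I^*$ is solvable if and only if $I$ is. Adjacent nodes of $I^*$ have positions that differ in at most one bit, and each position is used $O(s)$ times.

Let $T=T(I^*)$. For a vertex $v$ of $T^+$, let $\pos(v)=(x_v,y_v)$ be the position of its home, and put $D(v)=x_v-y_v$. Greedily give the vertices $O(s)$ \emph{names} so that the name determines the type, and so that distinct vertices have different names if they have the same position or are at distance at most 3. The \emph{tag} of $v$ consists of its name and the set of triples
$$\bigl(\name(w),\ \pos(w)-\pos(v),\ \|D(w)\|^2\bigr),$$
where $w$ ranges over $v$ and its neighbors. The \emph{key} of $v$ is $x_v$, $y_v$ or $x_v+y_v$, according as $v$ has type 0, 1 or 2. We identify the vertices that have the same tag and the same key.

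Degrees are bounded, there are at most $2s+1$ possible differences of positions, and $\|D(w)\|^2<d\,4^d$. So there are $2^{O(d)}$ tags. There are $2^{d^2+O(d)}$ keys. The number of vertices is therefore $2^{d^2+O(d)}=\sqrt N\,2^{O(\sqrt{\log N})}$.

The tags have the following property.
\begin{itemize}
\item[$(*)$] If $v$ and $v^*$ have the same tag and $w$ is a neighbor of $v$, then $v^*$ has a unique neighbor $w^*$ with the name of $w$. It satisfies $\pos(w^*)-\pos(w)=\pos(v^*)-\pos(v)$ and $\|D(w^*)\|=\|D(w)\|$.
\end{itemize}

To verify (F1), suppose that the edges $uv$ and $u^*v^*$ have the same image. By $(*)$, we have $\pos(u^*)-\pos(u)=\pos(v^*)-\pos(v)$. Since $u$ and $v$ have different types and the keys agree, two of the linear maps $x$, $y$, $x+y$ vanish on this difference. So it is zero. A vertex is determined by its name and position, and thus $u=u^*$ and $v=v^*$.

To verify (F2), suppose that the edges $uv$, $v^*w$ and $w^*u^*$ of $T^+$ are mapped onto a triangle. Here $u,u^*$ are identified and have type 0, $v,v^*$ are identified and have type 1, and $w,w^*$ are identified and have type 2. Since the keys agree,
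$$\pos(u^*)-\pos(u)=(0,b),\qquad\pos(v^*)-\pos(v)=(a,0)$$
for some vectors $a,b$. By $(*)$, each of $u$ and $v$ has a neighbor with the name of $w$. These two neighbors are at distance at most 3, so they are one vertex $w^\circ$. Again by $(*)$,
$$\pos(w^*)-\pos(w^\circ)=(0,b),\qquad\pos(w)-\pos(w^\circ)=(a,0).$$
As $w$ and $w^*$ have the same key, $a=b$.

Now $D(u^*)=D(u)-a$ has the same norm as $D(u)$, because $u$ and $u^*$ have the same tag. Applying $(*)$ to $v$, $v^*$ and the neighbor $u$ shows that $D(u)+a$ also has this norm. The parallelogram law gives $a=0$. Hence $u=u^*$, $v=v^*$ and $w=w^*$, and the three edges form a triangle of $T^+$.
\end{proof}

ETH asserts that, for some $\delta>0$, satisfiability of 3-CNF formulas with $N$ variables cannot be decided in time $O(2^{\delta N})$. By the sparsification lemma \cite{IPZ}, it rules out time $2^{o(N)}$ for formulas with $N$ clauses. Holyer's reduction \cite{Hol1} to 3-edge-coloring of cubic graphs has linear size. So ETH rules out time $2^{o(N)}$ for deciding whether a connected cubic graph on $N$ vertices is 3-edge-colorable.

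\begin{theorem}\label{th-lower-tw}
Under ETH, none of $\eg$, $\nog$ and $g$ can be computed in time $2^{o(k^2)}n^{O(1)}$ for $n$-vertex graphs of pathwidth, and hence treewidth, at most $k$.
\end{theorem}

\begin{proof}
Let $K$ be a connected cubic graph on $N$ vertices. Form a system $I$ whose elements are the edges of $K$ and the pairs $(v,i)$ with $v\in V(K)$ and $i\in\{1,2,3\}$. For each edge $e=uv$ and each $i$, there is a set adjacent to $e$, $(u,i)$ and $(v,i)$. This system is 3-regular and has $9N$ nodes. Its solutions are the 3-edge-colorings of $K$.

Lemmas~\ref{lm-gadget} and~\ref{lm-fold-tw} give a graph $G=G(H)$ with $O(N)$ vertices and pathwidth $O(\sqrt N)$. By Lemma~\ref{lm-double}, each of $\eg(G)$ and $g(G)$ tells us whether $K$ is 3-edge-colorable. For the nonorientable genus, attach a copy of $K_5$ at one vertex of $G$. The new graph has Euler genus $\eg(G)+1$, and this is attained by a nonorientable embedding. Its nonorientable genus is therefore $\eg(G)+1$. In each case, an algorithm as in the statement would decide the colorability of $K$ in time $2^{o(N)}$.
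\end{proof}

\begin{theorem}\label{th-lower-n}
Under ETH, there is a constant $C$ such that none of $\eg$, $\nog$ and $g$ can be computed for simple $n$-vertex graphs in time $O\bigl(2^{\,n^2/2^{C\sqrt{\log n}}}\bigr)$. In particular, none of them can be computed in time $O(2^{n^{2-\varepsilon}})$ for any $\varepsilon>0$.
\end{theorem}

\begin{proof}
Repeat the previous proof with Lemma~\ref{lm-fold-n} in place of Lemma~\ref{lm-fold-tw}. The graph $G$ is constructed in time polynomial in $N$, and it has $n\le\sqrt N\,2^{c\sqrt{\log N}}$ vertices for some constant $c$. If $C$ is large enough in terms of $c$, then $n^2/2^{C\sqrt{\log n}}=o(N)$. An algorithm as in the statement would again decide the colorability of $K$ in time $2^{o(N)}$.
\end{proof}

\end{document}
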